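# A sharper Seiberg–Witten inequality for Einstein four-manifolds, and new spin manifolds without Einstein metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a$ be the first Chern class of a spin$^c$ structure with non-zero Bauer–Furuta invariant on a closed Einstein 4-manifold with $b_+\ge2$, and suppose $a^+\neq0$. We prove that $5(a^+)^2+a^2<8(2\chi+3\tau)$. This strengthens the obstructions of LeBrun and of Ishida–LeBrun. It gives three new infinite families of simply connected topological spin 4-manifolds that satisfy the strict Hitchin–Thorpe inequality and carry infinitely many smooth structures without Einstein metrics.

## 1. Known and new results

Manifolds are closed, connected, oriented and four-dimensional. Write $E=2\chi+3\tau$, and let $a^+$ be the self-dual part of the harmonic representative of a class $a$. For $r\ge0$ put
$$M_{n,r}=nK3\,\#\,(n+r)(S^2\times S^2).$$
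This spin manifold has $2\chi-3|\tau|=4r+4>0$.

### Previous results

To my knowledge, the best previous results are the following.

LeBrun [Le1] proved that a monopole class $a$ on an Einstein manifold satisfies
$$(a^+)^2\le \tfrac32E. \tag{1}$$
Kotschick [Ko] noted the consequence $E\ge 8d$, where $d=(a^2-E)/4$ is the expected dimension of the moduli space.

Call symplectic manifolds $X_1,\dots,X_m$ with $b_1=0$ *admissible* if one of the following holds:

- $m=1$ and $b_+(X_1)\ge2$;
- $m\in\{2,3\}$ and every $b_+(X_i)\equiv3 \pmod 4$;
- $m=4$, every $b_+(X_i)\equiv3\pmod4$, and $\sum b_+(X_i)\equiv4\pmod8$.

Suppose $c=\sum c_1^2(X_i)>0$. LeBrun [Le1] for $m=1$, and Ishida–LeBrun [IL1, IL2] for $m\ge 2$, showed that $X_1\#\cdots\#X_m\#k\overline{\mathbb{CP}}{}^2$ has no Einstein metric if
$$3k+12(m-1)\ge c. \tag{2}$$

The main theorem of [IL1] deduces that $M_{n,1}$ has infinitely many smooth structures without Einstein metrics for $n\ge4$. Kotschick [Ko] extended this to $M_{3,1}$, to $M_{n,0}$ for odd $n\ge5$, and to $M_{n,4}$ for even $n\geq4$. Criterion (2) cannot reach any other $r\ge0$. Indeed, in the spin case $k=0$, and $16$ divides $c$ by Rochlin's theorem.

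For $b_+=1$, Răsdeaconu and Şuvaina [RS] found smooth structures without Einstein metrics on $\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$ for $5\le k\le8$.

### New results

**Theorem A.** *Let $(M,g)$ be Einstein, with a spin$^c$ structure whose first Chern class $a$ has $a^+\ne0$. Assume that either*

1. *$b_+\ge2$ and the Bauer–Furuta invariant is non-zero; or*
2. *$b_+=1$, $b_1=0$, $a^2>0$, and the small-perturbation Seiberg–Witten invariant is non-zero.*

*Then*
$$5(a^+)^2+a^2<8E .$$

If $d\ge0$, this gives $(a^+)^2<\frac75E$ in place of (1). Since $a^2\le(a^+)^2$, it also gives $E>12d$ in place of $E\ge8d$.

**Theorem B.** *Let $X_1,\dots,X_m$ be admissible, with $c=\sum c_1^2(X_i)>0$. Then $X_1\#\cdots\#X_m\#k\overline{\mathbb{CP}}{}^2$ has no Einstein metric if*
$$\tfrac72k+16(m-1)\ge c .$$

Thus both coefficients in (2) improve.

**Theorem C.** *Each of the following simply connected topological spin manifolds has infinitely many smooth structures that admit no Einstein metric:*
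$$M_{n,2}\ \ (n\ge2),\qquad M_{n,5}\ \ (n\ge3),\qquad M_{n,8}\ \ (n\ge5\text{ odd}).$$

**Theorem D.** *The topological manifold $\mathbb{CP}^2\#4\overline{\mathbb{CP}}{}^2$ has a smooth structure that admits no Einstein metric.*

### Method

Inequality (1) comes from a curvature estimate valid for all metrics. We use the Einstein equation within the estimate, in particular its consequence $\delta W^+=0$. We solve Seiberg–Witten equations with a steeper nonlinearity and derive six integral relations. An explicit combination of these gives the result.

Several ingredients have precedents. Rescaled Seiberg–Witten equations were used in [Le2]. The identity $P_2$ below is a weighted form of the Weitzenböck argument in [Le1]. The identity $S$ is a spinorial analogue of Sekigawa's formula for almost-Kähler Einstein metrics [Se]. The identities $D_1,D_2$ come from Chern's transgression forms [Ch]. I do not claim that Theorem A is sharp.

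## 2. The equations

Under the hypotheses of Theorem A, the usual Seiberg–Witten equations have a solution. If the scalar curvature were non-negative, the Weitzenböck formula would force the spinor to vanish, and hence $a^+=0$. We may therefore normalize so that
$$\operatorname{Ric}=-3g.$$

All inner products $\langle\,,\rangle$ are real, and $\Delta=\operatorname{tr}\nabla^2$. Greek indices run over $1,2,3$, and repeated indices are summed. Derivatives of components mean components of covariant derivatives.

Take a local frame
$$\omega_1=e^{12}+e^{34},\quad\omega_2=e^{13}+e^{42},\quad\omega_3=e^{14}+e^{23}$$
of $\Lambda^+$, and a similarly normalized frame $\omega'_\alpha$ of $\Lambda^-$. Define $I_\alpha,I'_\alpha$ by $\omega_\alpha=g(I_\alpha\cdot,\cdot)$ and $\omega'_\alpha=g(I'_\alpha\cdot,\cdot)$. On the positive spinor bundle $V^+$, let $J_\alpha$ be Clifford multiplication by $\omega_\alpha/2$. Then
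$$I_1I_2=I_3,\qquad J_1J_2=J_3,\qquad (I_\alpha X)\cdot\varphi=-X\cdot J_\alpha\varphi. \tag{3}$$

Let $W$ be the trace-free symmetric matrix of $W^+:\Lambda^+\to\Lambda^+$, with $|W|^2=\operatorname{tr}W^2$. Put $R=W-\mathrm{Id}$. For a connection $A$ on the determinant line bundle, write
$$iF_A=F_\alpha\omega_\alpha+F'_\alpha\omega'_\alpha,$$
and regard $F,F'$ as vectors in $\mathbb R^3$. Hodge theory and the Chern–Weil formulas give
$$2\pi^2(a^+)^2\le\int|F|^2,\qquad 2\pi^2a^2=\int(|F|^2-|F'|^2),\qquad 2\pi^2E=\int(3+|W|^2). \tag{4}$$

Since $g$ is Einstein, the curvature of $V^+$ is
$$\Omega=-\tfrac12(\omega_\alpha\otimes\Omega_\alpha+\omega'_\alpha\otimes iF'_\alpha),\qquad \Omega_\alpha=R_{\alpha\beta}J_\beta+iF_\alpha. \tag{5}$$
The Bianchi identities $\delta W^+=0$ and $dF_A=0$ read
$$I_\alpha\nabla W_{\alpha\beta}=0,\qquad I_\alpha\nabla F_\alpha=I'_\alpha\nabla F'_\alpha. \tag{6}$$

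For a section $\Phi$ of $V^+$, put $u=|\Phi|^2$ and $\sigma_\alpha=\langle i\Phi,J_\alpha\Phi\rangle$. Then $|\sigma|=u$.

**Lemma 1.** *There is a smooth solution of*
$$D_A\Phi=0,\qquad F=3u^3\sigma. \tag{7}$$
*It satisfies $0\le u\le1$, and $\{\Phi\ne0\}$ is dense.*

*Proof.* For $\lambda\in[0,1]$ consider
$$D_A\Phi=0,\qquad F=(1-\lambda+3\lambda u^3)\sigma. \tag{7$_\lambda$}$$
At $\lambda=0$ these are the usual equations, up to a constant rescaling of $\Phi$. The Weitzenböck formula gives
$$\Delta\Phi=(|F|-3)\Phi. \tag{8}$$
Hence $(1-\lambda)u+3\lambda u^4\le3$ at a maximum of $u$. So $u\le3$ for every $\lambda$, and $u\le1$ for $\lambda=1$.

Thus $\Phi$ and $F_A^+$ are uniformly bounded. The nonlinearity is polynomial in $\Phi,\bar\Phi$, so the usual Coulomb-gauge bootstrap applies. Modulo gauge, solutions are smooth and bounded in every Sobolev norm, uniformly in $\lambda$.

In case 1, let $\Psi_0$ be the monopole map of [BF], on Sobolev spaces of sufficiently high order. It is an $S^1$-equivariant compact perturbation of a linear Fredholm map, and preimages of bounded sets are bounded. Let $\Psi_1$ be the corresponding map for (7). Choose a compactly supported cutoff $\zeta:[0,\infty)\to[0,1]$ that equals $1$ on the norms of all gauge-fixed solutions of all the systems $(7_\lambda)$. Set
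$$\widetilde\Psi(x)=\Psi_0(x)+\zeta(\|x\|)\bigl(\Psi_1(x)-\Psi_0(x)\bigr).$$
The difference $\widetilde\Psi-\Psi_0$ is equivariant and compact, and has bounded image. The linear homotopy therefore preserves the boundedness condition uniformly. So $\widetilde\Psi$ represents the same non-zero stable cohomotopy class as $\Psi_0$, and must have a zero (compare [IL2, Prop. 6]). This zero $x$ solves $(7_\lambda)$ with $\lambda=\zeta(\|x\|)$. The choice of $\zeta$ forces $\lambda=1$.

In case 2, suppose that (7) has no solution. By compactness, this remains true after adding a small self-dual perturbation to the curvature equation. No $(7_\lambda)$ has a reducible solution for small perturbations, because $a^+\ne0$. For a generic small perturbation, the parametrized moduli space is then a compact oriented cobordism from the usual moduli space to the empty set. This contradicts the hypothesis.

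Finally, $\Phi\not\equiv0$ because $a^+\neq0$. Density follows from unique continuation. ∎

## 3. Pointwise algebra

Fix a solution of (7). Regard $\psi=\nabla\Phi$ as a section of $TM\otimes V^+$, and define
$$f=|F|=3u^4,\qquad e=|\psi|^2,\qquad e_0=u(3-f),\qquad \xi=\langle i\Phi,\psi\rangle\in TM,$$
$$\mu_\alpha=\langle i\psi,I_\alpha\psi\rangle,\qquad \mu'_\alpha=\langle i\psi,I'_\alpha\psi\rangle,\qquad T_{\alpha\beta}=\langle J_\beta\psi,I_\alpha\psi\rangle .$$
Let $T_0$ be the trace-free part of $T$. Equations (8) and (5) give
$$\tfrac12\Delta u=e-e_0,\qquad \operatorname{div}(I_\alpha\psi)=\Omega_\alpha\Phi. \tag{9}$$

**Lemma 2.** *The matrix $T$ is symmetric, $\operatorname{tr}T=e$, $|\mu'|\le e$, and*
$$|\mu|^2-|\mu'|^2=\tfrac13e^2-\tfrac12|T_0|^2 .$$

*Proof.* At a point, $TM\otimes_{\mathbb R}V^+\cong S^-\otimes S^+\otimes S^+$. The operators $I'_\alpha,I_\alpha,J_\alpha$ act on the three factors respectively. The Dirac equation says that $\psi$ is symmetric in the last two factors. In particular, $T$ is symmetric.

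On $\operatorname{Sym}^2S^+\cong\mathbb C^3$, the operator $L_\alpha=(I_\alpha+J_\alpha)/2$ is cross product with the $\alpha$-th basis vector, and
$$\tfrac12(I_\alpha J_\beta+I_\beta J_\alpha)=L_\alpha L_\beta+L_\beta L_\alpha+\delta_{\alpha\beta}.$$
View $\psi$ as a complex $2\times3$ matrix, and let $H=\psi^*\psi$. The last formula and $\mu_\alpha=\langle i\psi,L_\alpha\psi\rangle$ give
$$T=e\,\mathrm{Id}-2\operatorname{Re}H,\qquad|\mu|^2=2|\operatorname{Im}H|^2 .$$
Hence $\operatorname{tr}T=e$.

The eigenvalues of the non-negative $2\times2$ matrix $\psi\psi^*$ are $(e\pm|\mu'|)/2$. Thus $|\mu'|\le e$ and $|H|^2=(e^2+|\mu'|^2)/2$. It follows that
$$|T|^2=-e^2+4|\operatorname{Re}H|^2=e^2+2|\mu'|^2-2|\mu|^2 .$$
Now use $|T|^2=|T_0|^2+e^2/3$. ∎

Where $\Phi\ne0$, choose the frame so that $J_1\Phi=i\Phi$. Then $\sigma=(u,0,0)$ and $F=(f,0,0)$. Write
$$\psi=\theta_0\otimes\Phi+\theta_\alpha\otimes J_\alpha\Phi$$
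with real tangent vectors $\theta_0,\dots,\theta_3$. Put
$$t=\theta_0-I_1\theta_1,\qquad q=\theta_0+I_1\theta_1,\qquad\rho=|t|^2+|q|^2,\qquad w=W_{11}.$$

**Lemma 3.** *Where $\Phi\ne0$,*
$$\nabla u=u(t+q),\qquad I_1\xi=\tfrac u2(q-t),\qquad I_\alpha\nabla\sigma_\alpha=-2\xi,$$
$$\mu_1=u\rho-e,\qquad T_{11}=e-2u|t|^2 .$$

*Proof.* The first two formulas follow from $\nabla u=2u\theta_0$ and $\xi=u\theta_1$.

By (3), the Dirac equation is $\theta_0=I_\alpha\theta_\alpha$. Also $\nabla\sigma_\alpha=2\langle i\Phi,J_\alpha\psi\rangle$, so $\nabla\sigma=2u(\theta_0,\theta_3,-\theta_2)$. Hence
$$I_\alpha\nabla\sigma_\alpha=2uI_1(\theta_0-I_3\theta_3-I_2\theta_2)=-2u\theta_1 .$$

Put $\nu=I_2\theta_2-I_3\theta_3$. Since $t=I_2\theta_2+I_3\theta_3$, we have
$$e=u\left(|t|^2+\tfrac12|q|^2+\tfrac12|\nu|^2\right),\qquad 4\,\theta_0\cdot I_1\theta_1=|q|^2-|t|^2,\qquad4\,\theta_2\cdot I_1\theta_3=|\nu|^2-|t|^2 .$$
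The components of $i\psi$ and $J_1\psi$ are $(-\theta_1,\theta_0,\theta_3,-\theta_2)$ and $(-\theta_1,\theta_0,-\theta_3,\theta_2)$. Therefore
$$\mu_1=2u(\theta_0\cdot I_1\theta_1-\theta_2\cdot I_1\theta_3),\qquad T_{11}=2u(\theta_0\cdot I_1\theta_1+\theta_2\cdot I_1\theta_3).$$
Substitution gives the last two formulas. ∎

## 4. Six integral relations

Define smooth functions
$$\Pi=f^2-|F'|^2-3-|W|^2,\qquad B_0=\langle W,T_0\rangle+F'\cdot\mu',\qquad B=\langle R,T\rangle-F\cdot\mu+F'\cdot\mu' .$$
By Lemmas 2 and 3,
$$B=B_0+(f-1)e-fu\rho. \tag{10}$$

**Proposition 4.** *Let $h,\gamma$ be polynomials in $u$, with derivatives $h',\gamma'$. The following functions extend smoothly to $M$ and have integral zero:*
$$\begin{aligned}
P_1&=h\,(e-e_0)+\tfrac12h'u^2|t+q|^2,\\
P_2&=\gamma u^2(2\rho+w+2f-4)+\gamma'u^3\,q\cdot(t+q),\\
S&=u|W|^2+ufw+\langle W,T_0\rangle,\\
D_1&=B-u\Pi,\\
D_2&=u^2\Pi-2uB+\tfrac13e^2-\tfrac12|T_0|^2 .
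\end{aligned}$$
*Moreover, $\int Q\le0$, where*
$$Q=(1-u)(B_0-7e)+e(e-e_0).$$

*Proof.* **The function $P_1$.** By (9) and Lemma 3, it equals $\frac12\operatorname{div}(h\nabla u)$.

**The function $P_2$.** By Lemma 3, the smooth vector field
$$Z=\sigma_\alpha I_\alpha\xi+\tfrac12u\nabla u$$
equals $u^2q$. By (9), $\operatorname{div}(I_\alpha\xi)=\mu_\alpha+R_{\alpha\beta}\sigma_\beta+uF_\alpha$. Hence
$$\begin{aligned}
\operatorname{div}Z&=2|\xi|^2+u\mu_1+u^2(w-1+f)+\tfrac12|\nabla u|^2+u(e-e_0)\\
&=u^2(2\rho+w+2f-4).
\end{aligned}$$
Thus $P_2=\operatorname{div}(\gamma Z)$.

**The function $S$.** Take the divergence of $W_{\alpha\beta}\langle J_\beta\Phi,I_\alpha\psi\rangle$. The term containing $\nabla W$ vanishes by (6). By (9), what remains is
$$W_{\alpha\beta}(T_{\alpha\beta}+uR_{\alpha\beta}+F_\alpha\sigma_\beta)=S .$$

**The functions $D_1,D_2$.** Regard $V^+$ as a real rank-four bundle with its complex orientation. In an oriented orthonormal frame, with wedge products understood, define the global forms
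$$\Lambda_0=\epsilon_{jklm}\Omega^{jk}\Omega^{lm},\quad\Lambda_1=\epsilon_{jklm}\psi^j\psi^k\Omega^{lm},\quad\Lambda_2=\epsilon_{jklm}\psi^j\psi^k\psi^l\psi^m,$$
$$\Theta_0=\epsilon_{jklm}\Phi^j\psi^k\Omega^{lm},\qquad\Theta_1=\epsilon_{jklm}\Phi^j\psi^k\psi^l\psi^m .$$
Use $d^\nabla\psi=\Omega\Phi$ and $d^\nabla\Omega=0$. At a given point, choose the frame so that $\Phi=(\sqrt u,0,0,0)$. Then
$$d\Theta_0=\Lambda_1-\tfrac u4\Lambda_0,\qquad d\Theta_1=\Lambda_2-3u\,\epsilon_{1klm}\Omega^{1k}\psi^l\psi^m,$$
$$u\Lambda_1=du\wedge\Theta_0+2u\,\epsilon_{1klm}\Omega^{1k}\psi^l\psi^m .$$
Consequently,
$$d\left(\tfrac23\Theta_1-u\Theta_0\right)=\tfrac23\Lambda_2-2u\Lambda_1+\tfrac{u^2}4\Lambda_0 .$$

To evaluate these forms, let $K$ be one of the endomorphisms $i,J_1,J_2,J_3$. Then $\epsilon_{jklm}K^{lm}=\pm2K^{jk}$, with the plus sign only for $K=i$. Also
$$K^{jk}\psi^j\psi^k=\tfrac12\bigl(\langle K\psi,I_\alpha\psi\rangle\omega_\alpha+\langle K\psi,I'_\alpha\psi\rangle\omega'_\alpha\bigr).$$
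For $K=i$, the square of this 2-form is $\Lambda_2/3$. Together with (5), these facts give
$$\Lambda_0=4\Pi\,\mathrm{vol},\qquad\Lambda_1=B\,\mathrm{vol},\qquad\Lambda_2=\tfrac32(|\mu|^2-|\mu'|^2)\,\mathrm{vol}.$$
By Lemma 2, $d\Theta_0=D_1\,\mathrm{vol}$ and $d(\frac23\Theta_1-u\Theta_0)=D_2\,\mathrm{vol}$.

**The function $Q$.** Now let $k,l$ be tangent indices. Commuting derivatives and using $\operatorname{Ric}=-3g$ gives
$$\Delta\psi_l=\nabla_l\Delta\Phi-3\psi_l+2\Omega_{kl}\psi_k+(\nabla_k\Omega_{kl})\Phi .$$
Pair this with $\psi$. By (8), (5), (6) and Lemma 3, the first, third and fourth terms contribute, respectively,
$$\begin{aligned}
(f-3)e+\tfrac12\nabla f\cdot\nabla u&=(f-3)e+6u^5|t+q|^2,\\
\langle R,T\rangle+F\cdot\mu+F'\cdot\mu'&=B_0-(1+f)e+3u^5\rho,\\
-\xi\cdot I_\alpha\nabla F_\alpha&=\tfrac32u^5|q-t|^2+\tfrac92u^5(|q|^2-|t|^2).
\end{aligned}$$
Adding these and the term $-3e$, we get
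$$\tfrac12\Delta e=|\nabla\psi|^2+B_0-7e+3u^5\bigl(2|t|^2+3\,t\cdot q+5|q|^2\bigr)\ \ge\ B_0-7e .$$
The inequality holds on all of $M$ by continuity. Since $u\le1$,
$$\int(1-u)(B_0-7e)\le\tfrac12\int(1-u)\Delta e=-\tfrac12\int e\,\Delta u=-\int e(e-e_0).$$
This is $\int Q\le0$. ∎

## 5. Proof of Theorem A

Set
$$G=36f^2-6|F'|^2-48(3+|W|^2)+12D_1+9D_2+23S-6Q .$$
By (4) and Proposition 4,
$$12\pi^2\bigl(5(a^+)^2+a^2-8E\bigr)\le\int G=\int(G-P_1-P_2). \tag{11}$$
We choose
$$\gamma=29-12u+69u^3,\qquad h=30-6u-6u^2+36u^4-72u^5,$$
and show that $G-P_1-P_2$ is negative everywhere. We compute on the dense set $\{\Phi\ne0\}$.

**Step 1: the curvature terms.** Expanding with (10) gives
$$\begin{aligned}
G={}&G_1+G_2+23ufw+\bigl[(12-18u)(f-1)+42(1-u)+6e_0\bigr]e\\
&-(12-18u)fu\rho+36f^2-144-(12u-9u^2)(f^2-3),
\end{aligned}$$
where
$$\begin{aligned}
G_1&=-(6-12u+9u^2)|F'|^2+(6-12u)F'\cdot\mu'-3e^2,\\
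G_2&=-(48-35u+9u^2)|W|^2+(29-12u)\langle W,T_0\rangle-\tfrac92|T_0|^2 .
\end{aligned}$$

We have $G_1\le0$, because $|\mu'|\le e$ and
$$12(6-12u+9u^2)-(6-12u)^2=36(1-u^2)\ge0 .$$

For $G_2$, write $T_0=U+u^2\operatorname{diag}(\frac23,-\frac13,-\frac13)$. Lemma 3 gives $(T_0)_{11}=\frac23e-2u|t|^2$, so
$$\langle W,T_0\rangle=\langle W,U\rangle+u^2w,\qquad -\tfrac92|T_0|^2=-\tfrac92|U|^2-6u^2e+18u^3|t|^2+3u^4 .$$
The resulting quadratic form in $(W,U)$ is non-positive, because
$$18(48-35u+9u^2)-(29-12u)^2=23+66u+18u^2>0 .$$
Therefore
$$G_2\le(29-12u)u^2w-6u^2e+18u^3|t|^2+3u^4 .$$

**Step 2: cancellation.** Since $f=3u^4$ and $e_0=3u-3u^5$, our polynomials satisfy
$$\gamma u^2=(29-12u)u^2+23uf,$$
$$h=(12-18u)(f-1)+42(1-u)+6e_0-6u^2 .$$
So subtracting $P_1+P_2$ cancels all remaining terms in $e$ and $w$. We obtain
$$G-P_1-P_2\le-N(u)-u^2\bigl(C_1|t|^2+C_2\,t\cdot q+C_3|q|^2\bigr), \tag{12}$$
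where
$$\begin{aligned}
C_1&=36u^3-54u^4+2\gamma+\tfrac12h'-18u&&=55-48u+246u^3-234u^4,\\
C_2&=u\gamma'+h'&&=-6-24u+351u^3-360u^4,\\
C_3&=36u^3-54u^4+2\gamma+\tfrac12h'+u\gamma'&&=55-42u+453u^3-234u^4,
\end{aligned}$$
and
$$-N=36f^2-144+3u^4-(12u-9u^2)(f^2-3)+he_0+\gamma u^2(4-2f).$$

**Step 3: the terms in $t,q$.** On $[0,1]$,
$$C_1\ge55-48u+12u^3\ge19,\qquad C_3\ge55-42u+219u^3\ge34 .$$
The first cubic is decreasing on $[0,1]$. For the second, treat $u\le\frac12$ and $u\ge\frac12$ separately. Next,
$$C_2=-(6+24u+9u^3)+360u^3(1-u),\qquad0\le u^3(1-u)\le\tfrac{27}{256},$$
so $|C_2|\le39$. Since $39^2<4\cdot19\cdot34$, the quadratic form in (12) is non-negative. By continuity, $G-P_1-P_2\le-N(u)$ on all of $M$.

**Step 4: positivity of $N$.** The three products in $-N$ are
$$\begin{aligned}
-(12u-9u^2)(f^2-3)&=36u-27u^2-108u^9+81u^{10},\\
he_0&=90u-18u^2-18u^3+18u^5-198u^6+18u^7-108u^9+216u^{10},\\
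\gamma u^2(4-2f)&=116u^2-48u^3+276u^5-174u^6+72u^7-414u^9 .
\end{aligned}$$
Hence
$$N=144-126u-71u^2+66u^3-3u^4-294u^5+372u^6-90u^7-324u^8+630u^9-297u^{10}.$$
With $v=1-u$, direct expansion verifies the identity
$$\begin{aligned}
N={}&7(3u^4-2)^2+u^7v\,(10u^2-68uv+219v^2)\\
&+v^3(116+222u+247u^2+257u^3+333u^4+181u^5+173u^6).
\end{aligned}$$
Since $68^2<4\cdot10\cdot219$, all three summands are non-negative on $[0,1]$. The last is positive for $u<1$, and the first is positive at $u=1$. Thus $N>0$ on $[0,1]$.

The right side of (11) is therefore negative, which proves Theorem A. ∎

## 6. Applications

We use three published results.

- **Taubes [Ta].** The canonical spin$^c$ structure of a symplectic manifold with $b_+\ge2$ has Seiberg–Witten invariant $\pm1$. If $b_+=1$, the same holds in the chamber determined by the symplectic form $\omega$. When $K\cdot[\omega]>0$, where $K$ is the canonical class, this is the small-perturbation chamber of a compatible metric.
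- **Bauer–Furuta [BF] and Bauer [Ba]**, combined with Taubes's theorem. For admissible $X_1,\dots,X_m$, the connected sum of the canonical spin$^c$ structures has non-zero Bauer–Furuta invariant.
- **Ishida–LeBrun [IL2, Props. 3 and 6].** If $b_+\ge2$, only finitely many classes in $H^2(M;\mathbb Z)/\text{torsion}$ arise from spin$^c$ structures with non-zero Bauer–Furuta invariant.

### Proof of Theorem B

We choose the class as in [Le1, IL1]. Let $a_0=\sum c_1(X_i)$, and let $x_1,\dots,x_k$ be the exceptional classes. Regard the copies of $\overline{\mathbb{CP}}{}^2$ as symplectic blow-ups of $X_1$. Each reflection $x_j\mapsto-x_j$ is induced by a diffeomorphism. So every class $a=a_0+\sum\pm x_j$ has non-zero Bauer–Furuta invariant.

Suppose that $g$ is an Einstein metric. Choose the signs so that $\pm x_j\cdot a_0^+\ge0$ for every $j$. Then
$$(a^+)^2\ge(a_0^+)^2\ge c>0,\qquad a^2=c-k,\qquad E=c-k-4(m-1).$$
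Theorem A gives $6c-k<8c-8k-32(m-1)$. This says $\frac72k+16(m-1)<c$, contrary to the hypothesis. ∎

### Proof of Theorem C

By Park–Szabó [PS] (see also [Ko, §3]), there is a symplectic manifold $X$ homeomorphic to $K3\#4(S^2\times S^2)$. It has $b_+=7$ and $c_1^2=16$.

For $j\ge1$ and odd $p\ge3$, let $Y_{j,p}$ be the elliptic surface with Euler characteristic $24j$ over $\mathbb{CP}^1$ having one multiple fibre, of multiplicity $p$. It is a simply connected spin Kähler surface with $b_+=4j-1$ and $c_1^2=0$. Its canonical class is $(2j-1)p-1$ times a non-zero integral class; see [GS, §3.3].

For $s\in\{1,2,3\}$, consider
$$\underbrace{X\#\cdots\#X}_{s}\,\#\,Y_{j,p}. \tag{13}$$
When $s=3$, take $j$ even, so that $b_+=20+4j\equiv4\pmod8$. The summands are then admissible, with $m=s+1$ and $c=16s=16(m-1)$. By Theorem B, the manifold (13) has no Einstein metric.

By Freedman's classification [Fr], it is homeomorphic to
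$$(s+j)K3\,\#\,(4s+j-1)(S^2\times S^2)=M_{s+j,\,3s-1}.$$
These are exactly the manifolds listed in the theorem.

To distinguish smooth structures, we use the divisibility argument of [IL1]. Fix $s$ and $j$. Both classes $c_1(X)+\dots+c_1(X)\pm c_1(Y_{j,p})$ have non-zero Bauer–Furuta invariant. Their difference is non-zero and divisible by $(2j-1)p-1$. By the finiteness result above, the divisibility of such differences is bounded on any one smooth manifold. So infinitely many diffeomorphism types occur as $p\to\infty$. ∎

**Remark.** A recent preprint of Baykur [By] constructs symplectic manifolds homeomorphic to $\#3(S^2\times S^2)$. These have $b_+=3$ and $c_1^2=16$. Using one of them as $X$, with $j$ odd when $s=3$, the same proof covers $M_{n,2}$ and $M_{n,5}$ for all $n\ge1$, and $M_{n,8}$ for all odd $n\ge1$. Theorem C as stated does not depend on that preprint.

### Proof of Theorem D

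Akhmedov and Park [AP] constructed a minimal symplectic manifold $(X,\omega)$ homeomorphic to $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$. It has $K^2=7$, and it is neither rational nor ruled. By Liu [Li], a symplectic manifold with $K\cdot[\omega]<0$ is rational or ruled. Since $b_+=1$ and $K^2>0$, we also have $K\cdot[\omega]\ne0$. Thus $K\cdot[\omega]>0$, and this persists under small symplectic blow-ups.

Let $M=X\#2\overline{\mathbb{CP}}{}^2$, so that $E=5$. The classes $a=c_1(X)\pm x_1\pm x_2$ have $a^2=5>0$. Hence $a^+\neq0$ for every metric, and their small-perturbation invariants are independent of the metric. These invariants are non-zero, by Taubes's theorem and the reflections in $x_1,x_2$.

If $M$ had an Einstein metric, we could choose the signs as in the proof of Theorem B, so that $(a^+)^2\ge7$. Theorem A would give $5\cdot7+5<8\cdot5$, which is false. ∎
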